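\documentclass[leqno,12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dimH}{\dim_{\mathrm H}}

\begin{document}

\title{Dimension rigidity for invariant sets of the geodesic flow of a hyperbolic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the compact invariant sets of the geodesic flow of a closed real hyperbolic manifold whose Hausdorff dimension equals their topological dimension $k\ge2$. Such a set contains a $k$-dimensional unit tangent bundle of a totally geodesic submanifold, and coincides with it if the set is a connected topological manifold. We also show that the geodesic rays directed towards any compact set at infinity with equal positive dimensions accumulate on a totally geodesic submanifold of larger dimension.
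\end{abstract}

\noindent
Key words and phrases: geodesic flow, invariant submanifold, Hausdorff dimension, topological entropy, unipotent flow

\section{Statement of main results}
\label{sec:intro}

Let $M=\Gamma\backslash\Hn$ be a closed orientable manifold of curvature $-1$, and $(g_t)$ its geodesic flow on $T^1M$. By a {\it geodesic submanifold} we mean a closed connected manifold $N$ of dimension at least $2$ with a totally geodesic immersion into $M$; the case $N=M$ is allowed. We write $T^1N$ for the image of its unit tangent bundle in $T^1M$. This is a compact invariant set of dimension $2\dim N-1$.

Every compact metric space $X$ satisfies $\dim X\le\dimH X$, where $\dim$ is the topological dimension and $\dimH$ the Hausdorff dimension. Our subject is the case of equality.

\begin{problem}
\label{q:main}
Which compact invariant sets $\Sigma\subset T^1M$, and in particular which invariant topological submanifolds, satisfy $\dimH\Sigma=\dim\Sigma$?
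\end{problem}

This problem lies between two older lines of work.

The first starts from the questions of Smale and Hirsch on the invariant subsets of Anosov systems \cite{Hi}. For hyperbolic toral automorphisms, invariant sets containing sufficiently regular arcs contain translates of subtori (Franks \cite{Fr}, Ma\~n\'e \cite{Ma}). This fails for continuous arcs (Hancock \cite{Ha}), and Urba\'nski \cite{U} estimated the box dimension of the exceptional continua. For geodesic flows, Zeghib proved that the compact invariant $C^1$ submanifolds are algebraic; see \cite{Z1,Z2}, and \cite{Z3} for weaker regularity assumptions of Lipschitz type. These results on geodesic flows use tangent planes. A set as in Problem \ref{q:main} is not assumed to have any tangent, nor to have finite Hausdorff measure.

The second line concerns limit sets. A theorem of Bowen on quasi-circles \cite{Bo} has grown into the statement that the limit set of a geometrically finite group is a round sphere as soon as its two dimensions are equal and positive; see Bonk--Kleiner \cite{BK}, Kapovich \cite{Ka} and Das--Simmons--Urba\'nski \cite{DSU}. In these works a group acts on the set and carries its topology from large scales to small ones. A general invariant set $\Sigma$ comes with no such group. It need not be transitive or locally maximal, and its dimension may be carried by wandering orbits.

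Let $h(\Sigma)$ denote the topological entropy of $g_1$ on $\Sigma$. Our answer to Problem \ref{q:main} is as follows.

\begin{theorem}
\label{thm:main}
Let $\Sigma\subset T^1M$ be a compact invariant set of topological dimension $k\ge2$. Then the following three conditions are equivalent:
\begin{itemize}
\item[(i)] $\dimH\Sigma=k$.
\item[(ii)] $h(\Sigma)=\frac12(k-1)$.
\item[(iii)] $\Sigma$ contains $T^1N$ for a geodesic submanifold $N$ of dimension $h(\Sigma)+1$.
\end{itemize}
When they hold, $\dim T^1N=k$. When $k$ is even they fail, and in fact $\dimH\Sigma>k+1$.
\end{theorem}

\begin{corollary}
\label{cor:mfd}
Let $\Sigma\subset T^1M$ be an invariant set which is a closed connected topological manifold of dimension $k\ge2$. Then either $\Sigma=T^1N$ for a geodesic submanifold $N$, or $\dimH\Sigma>k$.
\end{corollary}

Thus Zeghib's classification in constant curvature holds, for instance, for submanifolds with local parametrizations that are H\"older continuous of every exponent less than $1$.

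We deduce Theorem \ref{thm:main} from a statement about sets with no invariance at all. Put $d=n-1$ and identify the universal cover of $M$ with the upper half-space $\R^d\times\R_{>0}$, in any way. For $x\in\R^d$, let $v_x\in T^1M$ be the image of the downward unit vector at $(x,1)$. To a compact set $K\subset\R^d$ we attach the compact invariant set
\[
\Omega(K):=\bigcap_{T>0}\overline{\{g_tv_x\mid x\in K,\ t\ge T\}}.
\]

\begin{theorem}
\label{thm:K}
Let $K\subset\R^d$ be compact with $\dim K=\dimH K=a\ge1$. Then $\Omega(K)$ contains $T^1N$ for a geodesic submanifold $N$ with $\dim N\ge a+1$.
\end{theorem}

The bound $a+1$ is optimal, as one sees by taking for $K$ a ball in the boundary of a lift of $N$. For smooth curves $K$, Shah \cite{Sh2} proved much finer equidistribution theorems.

The proof of Theorem \ref{thm:K} combines Ratner's theorem (Fact \ref{fact:Ratner}) with a lemma in Euclidean geometry (Lemma \ref{lem:straight}). The lemma says that $K$ has an $a$-dimensional supply of points from which it almost contains a long segment at most scales. Its underlying principle, that a continuum which bends at many scales has dimension greater than $1$, is due to Bishop and Jones \cite{BJ}. A version for a positive density of scales is in Graczyk--Jones--Mihalache \cite{GJM}, and David \cite{Da} treated higher dimensions under a topological hypothesis imposed at all points and scales. We have no such hypothesis, and we do not look for flat $a$-dimensional pieces of $K$. Instead we find only segments, count their base points, and recover the dimension of $N$ from the entropy of a limit measure.

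Our method needs the flow to expand horospheres by similarities, so it does not cover the other symmetric spaces of rank one. We also do not classify the invariant topological submanifolds with $\dimH\Sigma>k$.

Section \ref{sec:pre} collects the results we quote. In Section \ref{sec:pf} we prove Theorems \ref{thm:main} and \ref{thm:K} assuming Lemma \ref{lem:straight}, which is proved in Section \ref{sec:lemma}. Section \ref{sec:app} shows that condition (i) cannot be relaxed to $\dimH\Sigma\le k+\varepsilon$.

\section{Preliminaries}
\label{sec:pre}

Here we set up notation and state the known results on which the proofs depend.

\subsection{Horocycles}

Let $G=SO^\circ(n,1)$. Then $\Gamma\backslash G$ is the oriented frame bundle of $M$, and we have a projection
\[
\pi\colon\Gamma\backslash G\to\Gamma\backslash G/Z=T^1M,\qquad Z\simeq SO(d).
\]
The geodesic flow is induced by right multiplication by a subgroup $A=\{a_t\}$ commuting with $Z$. The expanding horospherical subgroup $\{u_x\mid x\in\R^d\}$ is normalized by $Z$, which acts on it by rotations, and
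\begin{equation}
\label{eq:comm}
u_xa_t=a_tu_{e^tx}.
\end{equation}
We have $v_x=\pi(z_0u_x)$ for a suitable $z_0\in\Gamma\backslash G$. All non-trivial elements of $\Gamma$ are loxodromic, whereas no element $u_xm$ with $m\in Z$ is. Hence
\begin{equation}
\label{eq:inj}
\pi(zu_x)\neq\pi(z)\qquad(z\in\Gamma\backslash G,\ x\neq0).
\end{equation}

The following is Ratner's theorem on the closure and equidistribution of unipotent orbits, in the explicit form that it takes for our group.

\begin{fact}[{\cite{Ra}, \cite{Sh1}; see also \cite[Thm.\ 1.2 (2)]{LO}}]
\label{fact:Ratner}
Let $z\in\Gamma\backslash G$ and $0\neq\xi\in\R^d$. There exist $b\in\R^d$ and a closed subgroup $L\supset A$ of $G$ such that
\[
\overline{\{zu_{s\xi}\mid s\ge0\}}=zu_bLu_{-b},
\]
and such that $\pi(zu_bL)=T^1N$ for a geodesic submanifold $N$.
\end{fact}

There are only countably many sets $T^1N$. Indeed, a lift of $N$ to $\Hn$ is determined by its stabilizer, which is a finitely generated subgroup of $\Gamma$. The geodesic flow of $N$ has entropy $\dim N-1$, so $h(T^1N)\le\dim N-1$.

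\subsection{Entropy}

A set $E\subset T^1M$ is {\it $(T,\varepsilon)$-separated} if any two of its points are at distance at least $\varepsilon$ after applying $g_t$ for some integer $0\le t<T$. The next statement is the main step of Misiurewicz's proof of the variational principle.

\begin{fact}[{\cite[proof of Thm.\ 8.6]{W}}]
\label{fact:Mis}
Let $\varepsilon>0$, let $T_i\to\infty$ be integers, and let $E_i$ be non-empty $(T_i,\varepsilon)$-separated sets. Assume that the measures
\[
\mu_i:=\frac1{T_i\,\#E_i}\sum_{v\in E_i}\sum_{t=0}^{T_i-1}\delta_{g_tv}
\]
converge weakly to $\mu$. Then $\mu$ is $g_1$-invariant and $h_\mu(g_1)\ge\limsup_i T_i^{-1}\log\#E_i$.
\end{fact}

Since the flow is conformal on its stable and unstable leaves, with exponents $\pm1$, the dimension formula for conformal hyperbolic flows reads as follows.

\begin{fact}[\cite{BW}]
\label{fact:dim}
An ergodic invariant probability measure $\mu$ of the geodesic flow has pointwise dimension $2h_\mu(g_1)+1$ almost everywhere.
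\end{fact}

\subsection{Topological dimension}

We use the finite and countable sum theorems for closed sets and the inequality $\dim(X\times Y)\le\dim X+\dim Y$; see \cite{E}. Let $A,B$ be disjoint closed subsets of $K$. A closed set $S\subset K$ is a {\it partition} between them if $K\setminus S$ is the union of two disjoint open sets containing $A$ and $B$ respectively.

\begin{fact}[Eilenberg--Otto, see {\cite[Thm.\ 1.7.9]{E}}]
\label{fact:EO}
Let $K$ be a compact metric space with $\dim K\ge a\ge1$. There exist pairs $(A_l,B_l)$, $1\le l\le a$, of disjoint closed subsets such that $S_1\cap\dots\cap S_a\neq\emptyset$ whenever each $S_l$ is a partition between $A_l$ and $B_l$.
\end{fact}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:K}}
\label{sec:pf}

We first pass from $\Sigma$ to a set at infinity and state the Euclidean lemma. The two theorems are then proved from these.

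\subsection{Reduction to the sphere at infinity}

The flip $v\mapsto-v$ preserves dimensions and entropy, and it preserves each $T^1N$. The upper bound for the dimension in the next lemma is of the type obtained by Fathi \cite{Fa}.

\begin{lemma}
\label{lem:end}
Let $\Sigma\neq\emptyset$ be a compact invariant set, $k=\dim\Sigma$ and $h=h(\Sigma)$.
\begin{itemize}
\item[(1)] $\dimH\Sigma=2h+1$.
\item[(2)] After flipping $\Sigma$ if necessary, there exist a half-space model and a compact set $K\subset\R^d$ with
\[
\lfloor k/2\rfloor\le\dim K\le\dimH K\le h,\qquad\Omega(K)\subset\Sigma .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small $\varepsilon>0$ and cover $\Sigma$ by finitely many compact subsets of diameter less than $\varepsilon$. Let $U\subset T^1\Hn$ be an isometric lift of one of them. Let $K^+$ and $K^-$ be the sets of forward and backward endpoints of the vectors of $U$.

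Suppose that the images of $w,w'\in U$ are not $(T,\varepsilon)$-separated. As $\varepsilon$ is small, the orbits of $w$ and $w'$ themselves stay $\varepsilon$-close at the times $0,1,\dots,T-1$. Their forward endpoints are therefore within distance $Ce^{-T}$, where $C$ depends only on $U$. So the cardinality of a $2Ce^{-T}$-separated subset of $K^+$ is at most that of a largest $(T,\varepsilon)$-separated subset of $\Sigma$. Hence $K^+$ has upper box dimension at most $h$. The same holds for $K^-$, by reversing time.

The Hopf coordinates give a bi-Lipschitz embedding of $U$ into $K^-\times K^+\times\R$. Thus $\dimH\Sigma\le2h+1$. The opposite inequality follows from Fact \ref{fact:dim} and the variational principle. This proves (1).

By the sum theorem we may choose $U$ with $\dim U=k$. Then $k\le\dim K^-+\dim K^++1$, so after a flip $\dim K^+\ge\lfloor k/2\rfloor$. The set $K:=K^+$ has small diameter, and we choose the model so that $\infty\notin K$. For $x\in K$, the ray of $v_x$ is asymptotic to an orbit in $\Sigma$. By compactness $\dist(g_tv_x,\Sigma)\to0$ uniformly in $x\in K$, whence $\Omega(K)\subset\Sigma$.
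\end{proof}

\begin{defin}
\label{def:straight}
Let $0<\delta<1$. A set $K\subset\R^d$ is {\it $\delta$-straight at} $(x,t)\in K\times\R$ if there is a unit vector $\xi$ such that
\[
\dist(x+se^{-t}\xi,\,K)\le\delta e^{-t}\qquad\text{for all }0\le s\le1/\delta .
\]
\end{defin}

The proof of the following lemma is given in Section \ref{sec:lemma}.

\begin{lemma}
\label{lem:straight}
Let $K\subset\R^d$ be compact with $\dim K=\dimH K=a\ge1$, and let $0<\delta<1$. For arbitrarily large integers $T$, there is a finite set $E\subset K$ with the following properties:
\begin{itemize}
\item[(a)] distinct points of $E$ are at distance at least $\frac12e^{-T}$;
\item[(b)] $\#E\ge e^{(a-\delta)T}$;
\item[(c)] for each $x\in E$, the set $K$ is $\delta$-straight at $(x,t)$ for all but at most $\delta T$ of the integers $0\le t<T$.
\end{itemize}
\end{lemma}

\subsection{Proof of Theorem \ref{thm:K}}

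Write $\Omega=\Omega(K)$. Choose $\delta_i\to0$, and let $T_i\to\infty$ and $E_i\subset K$ be given by Lemma \ref{lem:straight} for $\delta=\delta_i$.

\medskip
{\bf Step 1.} {\it A measure of entropy at least $a$.}
Put $D=\max(\operatorname{diam}K,1)$. By (\ref{eq:inj}) and compactness, there is $\varepsilon>0$ such that $\pi(z)$ and $\pi(zu_w)$ are at distance at least $\varepsilon$ whenever $\frac1{2e}\le|w|\le D$.

Let $x\neq x'$ be in $E_i$, and let $t\ge0$ be the least integer with $e^t|x'-x|\ge\frac1{2e}$. Then $t<T_i$ by (a), and $e^t|x'-x|\le D$. By (\ref{eq:comm}),
\[
g_tv_x=\pi(z_0u_xa_t),\qquad g_tv_{x'}=\pi(z_0u_xa_t\,u_{e^t(x'-x)}).
\]
So the vectors $v_x$, $x\in E_i$, are distinct and form a $(T_i,\varepsilon)$-separated set. Let $\mu_i$ be the corresponding measures of Fact \ref{fact:Mis}. After passing to a subsequence they converge to a $g_1$-invariant probability measure $\mu$, and (b) gives
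\begin{equation}
\label{eq:ent}
h_\mu(g_1)\ge a .
\end{equation}

{\bf Step 2.} {\it Almost every vector is the origin of a half-horocycle in $\Omega$.}
For $\theta>0$, let $F_\theta$ be the set of vectors $\pi(z)$ for which there is a unit vector $\xi$ with
\[
\dist(\pi(zu_{s\xi}),\Omega)\le\theta\qquad(0\le s\le1/\theta).
\]
The condition does not depend on the choice of $z$ in its fibre, and $F_\theta$ is closed. By the definition of $\Omega$, there is $t_\theta$ such that $\dist(g_tv_x,\Omega)\le\theta/2$ for all $x\in K$ and $t\ge t_\theta$.

Suppose that $K$ is $\delta_i$-straight at $(x,t)$ with direction $\xi$. For $0\le s\le1/\delta_i$, we can write $x+se^{-t}\xi=x'+e^{-t}w$ with $x'\in K$ and $|w|\le\delta_i$. Then
\[
z_0u_xa_t\,u_{s\xi}=z_0u_{x'}a_t\,u_w .
\]
Hence $g_tv_x\in F_\theta$, provided that $t\ge t_\theta$ and that $i$ is large in terms of $\theta$. By (c), $\mu_i(F_\theta)\ge1-\delta_i-(t_\theta+1)/T_i$ for large $i$. As $F_\theta$ is closed, $\mu(F_\theta)=1$.

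Now let $\theta\to0$ along a sequence and use the compactness of the unit sphere. We find that $\mu$-almost every $v=\pi(z)$ admits a unit vector $\xi$ with
\begin{equation}
\label{eq:half}
\pi(zu_{s\xi})\in\Omega\qquad\text{for all }s\ge0 .
\end{equation}

{\bf Step 3.} {\it Almost every vector is tangent to a geodesic submanifold.}
Let $v=\pi(z)$ satisfy (\ref{eq:half}), and take $b$, $L$ and $N$ as in Fact \ref{fact:Ratner}. The set $\pi^{-1}(\Omega)$ is closed and $A$-invariant, and it contains $zu_bLu_{-b}$. Since $A\subset L$, it also contains
\[
zu_bLu_{-b}\,a_{-t}=zu_bL\,u_{-e^{-t}b}.
\]
Letting $t\to+\infty$ gives $T^1N\subset\Omega$. Likewise $za_{-t}=(zu_ba_{-t})u_{-e^{-t}b}$, so $\dist(g_{-t}v,T^1N)\to0$. By the Poincar\'e recurrence theorem, almost every $v$ is a limit point of its own backward orbit. Such a vector $v$ therefore belongs to $T^1N$.

We have shown that $\mu$ is carried by the countable union of those sets $T^1N$ that lie in $\Omega$. Almost every ergodic component of $\mu$ is then carried by one of them. If all these $N$ had dimension at most $a$, almost every component would have entropy at most $a-1$. This would contradict (\ref{eq:ent}), and Theorem \ref{thm:K} follows. \qed

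\subsection{Proof of Theorem \ref{thm:main}}

Write $h=h(\Sigma)$ and let $K$ be as in Lemma \ref{lem:end}. Part (1) of that lemma gives (i) $\iff$ (ii). If (iii) holds, then
\[
k\ge\dim T^1N=2h+1=\dimH\Sigma\ge k,
\]
so (i) holds and $\dim T^1N=k$.

We always have $h\ge\lfloor k/2\rfloor\ge1$. Suppose that $h=\lfloor k/2\rfloor$. Then $\dim K=\dimH K=h$, and Theorem \ref{thm:K} gives $T^1N\subset\Sigma$ with $\dim N\ge h+1$. Comparing dimensions,
\[
2\lfloor k/2\rfloor+1\le2\dim N-1\le k .
\]
So $k$ is odd and $\dim N=h+1$.

Condition (ii) forces $h=\lfloor k/2\rfloor$, and hence implies (iii). If $k$ is even, the same argument shows that $h>k/2$, that is, $\dimH\Sigma>k+1$. \qed

\begin{proof}[Proof of Corollary \ref{cor:mfd}]
Assume $\dimH\Sigma=k$, and take $N$ as in Theorem \ref{thm:main}. The unit tangent bundle of $N$ is a closed $k$-manifold, and it maps to $\Sigma$ continuously and locally injectively. Its image is compact, and it is open in $\Sigma$ by invariance of domain. Since $\Sigma$ is connected, the image is $\Sigma$.
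\end{proof}

\subsection{Dense geodesic rays}

Theorem \ref{thm:K} also has the following consequence for individual rays.

\begin{corollary}
\label{cor:dense}
Assume that $M$ has no geodesic submanifold of dimension less than $n$. Let $C\subset\R^d$ be a compact connected set with $\dimH C=1$. Then the ray $\{g_tv_x\mid t\ge0\}$ is dense in $T^1M$ for all $x$ in a dense $G_\delta$ subset of $C$.
\end{corollary}

\begin{proof}
For a non-empty open set $O\subset T^1M$, the set of $x\in C$ whose ray meets $O$ is open in $C$. By Baire's theorem, it suffices to show that it is dense. Every non-empty open subset of $C$ contains a compact connected set $C'$ with more than one point. We have $\dim C'=\dimH C'=1$, so $\Omega(C')=T^1M$ by Theorem \ref{thm:K}. In particular, the ray of some $x\in C'$ meets $O$.
\end{proof}

\section{Proof of Lemma \ref{lem:straight}}
\label{sec:lemma}

It remains to prove Lemma \ref{lem:straight}. We treat a single polygonal path first, and then cut $K$ into a family of continua that can be approximated by such paths. Throughout, $J\ge10$ is an integer and
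\[
Q:=e^J,\qquad r_j:=Q^{-j},\qquad\varepsilon:=Q^{-3}.
\]

\subsection{Polygonal paths}

Let $\sigma$ be a polygonal path in $\R^d$ in which every edge $e$ carries an integer label $n(e)$. We call $e$ {\it good} if it contains a point $z$ with the following property. For all $j\in\{1,\dots,n(e)-2\}$, with at most $n(e)/J$ exceptions, there is a unit vector $\xi$ such that each point $z+s\xi$, $0\le s\le r_j/2$, lies within $4r_{j+1}$ of an edge with label at least $j+2$.

\begin{lemma}
\label{lem:path}
Assume that the endpoints of $\sigma$ are at distance at least $r_1$, that every edge $e$ has $n(e)\ge8J$ and length at most $2r_{n(e)}$, and that
\begin{equation}
\label{eq:short}
\sum_e r_{n(e)}^{1+\varepsilon}\le\frac1{16Q^2}.
\end{equation}
Then $\displaystyle\sum_{e\text{ good}}r_{n(e)}\ge\frac1{8Q^2}$.
\end{lemma}

\begin{proof}
We regard edges and subarcs of $\sigma$ as closed intervals of the parameter. For an arc $I$, let $\ell(I)$ be the distance between its endpoints.

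\medskip
{\bf Step 1.} {\it A tree of arcs.}
The unique arc of level $1$ is the initial part of $\sigma$, up to the first time that it reaches distance $r_1$ from its origin.

An arc $I$ of level $j$ is {\it terminal} if it meets an edge with label at most $j+1$. Otherwise we cut it into consecutive arcs of level $j+1$, called its {\it children}. Each child ends when it first reaches distance $r_{j+1}$ from its own origin, or at the end of $I$ if this never happens.

Thus an arc $I$ of level $j$ lies in the closed ball of radius $r_j$ about its origin. We call it {\it full} if $\ell(I)=r_j$. Among the children of an arc, only the last can fail to be full. The tree is finite, because there are finitely many labels.

A terminal arc $I$ of level $j$ has a non-terminal parent. Hence it meets an edge with label exactly $j+1$; we choose one and call it $e(I)$. For a given edge $e$, the terminal arcs with $e(I)=e$ do not overlap, and at most two of them are not contained in $e$. Therefore
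\begin{equation}
\label{eq:charge}
\sum_{e(I)=e}\ell(I)\le2r_{n(e)-1}+2r_{n(e)}\le4Q\,r_{n(e)} .
\end{equation}

{\bf Step 2.} {\it A random branch.}
Starting from the arc $I_1$ of level $1$, choose $I_{j+1}$ among the children of $I_j$ with probability proportional to $\ell(I_{j+1})$. Stop on reaching a terminal arc $I_\tau$, and put $\nu:=\tau+1=n(e(I_\tau))$. For $j<\tau$, set
\[
\kappa_j:=\frac1{\ell(I_j)}\sum_{I'\text{ child of }I_j}\ell(I').
\]
Then $\kappa_j\ge1$ by the triangle inequality. The transition probabilities telescope, so the probability of a branch $(I_1,\dots,I_\tau)$ is
\begin{equation}
\label{eq:prob}
\frac{\ell(I_\tau)}{r_1\,\kappa_1\cdots\kappa_{\tau-1}}\le\frac{\ell(I_\tau)}{r_1}.
\end{equation}
From (\ref{eq:prob}), (\ref{eq:charge}) and (\ref{eq:short}),
\[
\mathbb{E}\bigl[r_\nu^{\varepsilon}\,\kappa_1\cdots\kappa_{\tau-1}\bigr]\le4Q^2\sum_er_{n(e)}^{1+\varepsilon}\le\frac14 .
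\]
So $\sum_{j<\tau}\log\kappa_j\le\varepsilon J\nu$ with probability at least $3/4$. Since $\log(1+Q^{-2})\ge\frac12Q^{-2}$, in that event
\begin{equation}
\label{eq:bent}
\#\{j<\tau\mid\kappa_j>1+Q^{-2}\}\le2J\nu/Q .
\end{equation}

{\bf Step 3.} {\it Most arcs of the branch are full.}
Put $V_j=1$ if $I_j$ is full, and $V_j=2\sqrt{r_j/\ell(I_j)}>2$ otherwise. Let $b_j$ be the number of arcs among $I_1,\dots,I_j$ that are not full. We claim that, for $j<\tau$,
\begin{equation}
\label{eq:super}
\mathbb{E}\bigl[2^{(b_{j+1}-b_j)/2}\,V_{j+1}\mid I_j\bigr]\le(1+2/Q)\,V_j .
\end{equation}

Suppose first that $I_j$ has no full child. Then it is its own only child and is full at neither level. The left side of (\ref{eq:super}) equals $\sqrt{2/Q}\,V_j$.

Suppose next that $I_j$ has $m\ge1$ full children. Write $ur_{j+1}$ for the value of $\ell$ on the remaining child, with $0\le u<1$, and $u=0$ if there is none. The left side of (\ref{eq:super}) equals
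\[
\frac{m+2\sqrt{2u}}{m+u}\le\frac{m+1+2u}{m+u}=1+\frac{1+u}{m+u}.
\]
This is at most $2$, which suffices if $I_j$ is not full. If $I_j$ is full, then $m+u\ge Q$ and we get the bound $1+2/Q$. The claim is proved.

Hence $2^{b_j/2}V_j(1+2/Q)^{-j}$, stopped at $\tau$, is a supermartingale with initial value at most $1$. With probability at least $3/4$ its final value is at most $4$. In that event $2^{b_\tau/2}\le4e^{2\tau/Q}$, and so
\begin{equation}
\label{eq:full}
b_\tau\le4+6\nu/Q .
\end{equation}

{\bf Step 4.} {\it Conclusion.}
With probability at least $1/2$, both (\ref{eq:bent}) and (\ref{eq:full}) hold. Fix such a branch. As $\nu\ge8J$ and $J\ge10$, we have $4+(2J+6)\nu/Q\le\nu/J$. Thus for all $j\in\{1,\dots,\nu-2\}$, with at most $\nu/J$ exceptions, the arc $I_j$ is full and $\kappa_j\le1+Q^{-2}$.

Take such a $j$, and let $p,q$ be the endpoints of $I_j$, so that $|p-q|=r_j$. Every endpoint $w$ of a child satisfies
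\[
|w-p|+|w-q|\le(1+Q^{-2})\,r_j .
\]
This implies $\dist(w,[p,q])\le r_{j+1}$. Indeed, if $w$ projects orthogonally into the segment, the left side is at least $(r_j^2+4\dist(w,[p,q])^2)^{1/2}$. Otherwise it is at least $r_j+\dist(w,[p,q])$.

It follows that $I_j$ lies within $2r_{j+1}$ of $[p,q]$. Since $I_j$ joins $p$ to $q$, its orthogonal projection to the line $pq$ covers $[p,q]$. So every point of $[p,q]$ also lies within $2r_{j+1}$ of $I_j$.

Choose a point $z$ common to $I_\tau$ and $e(I_\tau)$. It lies on $I_j$. Let $z'\in[p,q]$ be the point nearest to $z$, and let $\xi$ be the unit vector pointing from $z'$ to the farther of $p$ and $q$. For $0\le s\le r_j/2$ we have $z'+s\xi\in[p,q]$, and hence $\dist(z+s\xi,I_j)\le4r_{j+1}$. As $I_j$ is not terminal, all edges meeting it have label at least $j+2$. We conclude that $e(I_\tau)$ is good.

By (\ref{eq:prob}), the terminal arcs $I$ for which $e(I)$ is good satisfy $\sum\ell(I)\ge r_1/2$. Now (\ref{eq:charge}) gives the lemma.
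\end{proof}

\subsection{Slicing}

Let $K$, $a$ and $\delta$ be as in Lemma \ref{lem:straight}, and take pairs $(A_l,B_l)$ as in Fact \ref{fact:EO}. These sets are non-empty, since otherwise the empty set would be a partition. Put
\[
\eta:=\min_l\dist(A_l,B_l)>0,\qquad f_l:=\dist(\,\cdot\,,A_l).
\]
Give the cube $Y:=(0,\eta)^{a-1}$ its normalized Lebesgue measure; it is a single point if $a=1$. For $y=(y_2,\dots,y_a)\in Y$, let
\[
K_y:=\{x\in K\mid f_l(x)=y_l\text{ for }2\le l\le a\}.
\]

\begin{lemma}
\label{lem:slice}
For every $y\in Y$, the set $K_y$ contains a compact connected set meeting both $A_1$ and $B_1$.
\end{lemma}

\begin{proof}
Suppose not. Then the compact set $K_y$ is a disjoint union of closed sets $K'\supset A_1\cap K_y$ and $K''\supset B_1\cap K_y$. The closed sets $A_1\cup K'$ and $B_1\cup K''$ are disjoint. A partition $S_1$ between them is a partition between $A_1$ and $B_1$ that misses $K_y$. For $l\ge2$, the set $S_l=K\cap f_l^{-1}(y_l)$ is a partition between $A_l$ and $B_l$. Then $S_1\cap\dots\cap S_a=S_1\cap K_y$ is empty, contrary to Fact \ref{fact:EO}.
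\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:straight}]
Put $c=\lceil\log(5/\delta)\rceil$. Fix $J\ge10$ so large that $J\ge2(2c+1)/\delta$ and $r_1\le\eta$. Let $n_0\ge\max(8J,4/\delta)$ be a large integer.

Since $\dimH K<a+\varepsilon$, we can cover $K$ by finitely many open balls $D_i$, with centres $p_i\in K$ and radii $\rho_i=r_{n_i}$, $n_i\ge n_0$, such that
\begin{equation}
\label{eq:cover}
(2/\eta)^{a-1}\sum_i\rho_i^{a+\varepsilon}\le\frac1{32Q^2}.
\end{equation}
We may assume that distinct balls of the same radius $\rho$ have centres at distance at least $\rho/2$. To arrange this, start from a cover by balls of radii $\rho_i/2$, keep a maximal $\rho/2$-separated set of centres for each value of $\rho$, and double the radii.

Call an index $i$ {\it straight} if $K$ is $\delta$-straight at $(p_i,t)$ for all but at most $\delta n_iJ$ of the integers $0\le t<n_iJ$. Let
\[
Y_i:=\{y\in Y\mid|y_l-f_l(p_i)|\le\rho_i\text{ for }2\le l\le a\}.
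\]
This set has measure at most $(2\rho_i/\eta)^{a-1}$. Since the $f_l$ are $1$-Lipschitz, $y\in Y_i$ whenever $D_i$ meets $K_y$. By (\ref{eq:cover}), the inequality
\begin{equation}
\label{eq:y}
\sum_{i:\,y\in Y_i}\rho_i^{1+\varepsilon}\le\frac1{16Q^2}
\end{equation}
holds for a set of $y$ of measure at least $1/2$.

Fix such a $y$. By Lemma \ref{lem:slice}, there is a chain of distinct balls $D_i$, all meeting $K_y$ and with consecutive ones intersecting, which leads from a point of $A_1$ to a point of $B_1$. Joining these two points through the successive intersections gives a polygonal path with one edge in each ball of the chain. Give the edge in $D_i$ the label $n_i$. By (\ref{eq:y}), Lemma \ref{lem:path} applies to this path.

We claim that $i$ is straight if the edge in $D_i$ is good. Let $z$ be the point in the definition of a good edge. Let $j\le n_i-2$ be a non-exceptional level, with direction $\xi$. We have $|p_i-z|\le r_{j+2}$, and every edge with label at least $j+2$ lies within $r_{j+2}$ of $K$. Hence
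\[
\dist(p_i+s\xi,K)\le4r_{j+1}+2r_{j+2}\le5r_{j+1}\qquad(0\le s\le r_j/2).
\]
So $K$ is $\delta$-straight at $(p_i,t)$ whenever $jJ+c\le t\le(j+1)J-c$. Among the integers $0\le t<n_iJ$, those left out number at most $2J$ for the levels $0$ and $n_i-1$, at most $n_i$ for the exceptional levels, and at most $2cn_i$ for the margins. By the choice of $J$ and $n_0$,
\[
2J+(2c+1)n_i\le\delta n_iJ,
\]
which proves the claim.

Lemma \ref{lem:path} therefore gives
\[
\sum_{i\text{ straight},\ y\in Y_i}\rho_i\ge\frac1{8Q^2}
\]
for every $y$ satisfying (\ref{eq:y}). Integrating over $Y$, we obtain
\[
\sum_{i\text{ straight}}\rho_i^a\ge c_0:=\frac{(\eta/2)^{a-1}}{16Q^2}.
\]
The constant $c_0$ does not depend on $n_0$, so we may assume that $\sum_{m\ge n_0}e^{-\delta mJ}<c_0$. Then for some $m\ge n_0$, the set
\[
E:=\{p_i\mid i\text{ is straight and }n_i=m\}
\]
satisfies $\#E\cdot e^{-amJ}\ge e^{-\delta mJ}$. It has properties (a), (b) and (c) with $T=mJ$, and $T\ge n_0J$ is as large as we wish.
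\end{proof}

\section{Appendix --- the nearly Fuchsian case}
\label{sec:app}

In view of the last assertion of Theorem \ref{thm:main}, one may ask whether there is also a gap in the possible values of $\dimH\Sigma-\dim\Sigma$ when $\dim\Sigma$ is odd. The surface subgroups of Kahn and Markovic show that there is none in general, even for a fixed manifold.

\begin{proposition}
Let $M$ be a closed orientable hyperbolic $3$-manifold with no geodesic surface. For every $\varepsilon>0$, there is a compact invariant set $\Sigma\subset T^1M$ with
\[
\dim\Sigma=3<\dimH\Sigma\le3+2\varepsilon .
\]
\end{proposition}

For examples of such manifolds, see \cite[Sect.\ 5.3]{MR}.

\begin{proof}
By \cite[Thm.\ 1.1]{KM}, the group $\Gamma$ has a subgroup $\Gamma'$ that is conjugate to a cocompact Fuchsian group by a $(1+\varepsilon)$-quasiconformal homeomorphism of the sphere. Such a homeomorphism is H\"older continuous of exponent $1/(1+\varepsilon)$. So the limit set $\Lambda$ of $\Gamma'$ is a Jordan curve of upper box dimension at most $1+\varepsilon$.

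Let $\Sigma$ be the image in $T^1M$ of the set of vectors with both endpoints in $\Lambda$. It is invariant, and it is compact because $\Gamma'$ is convex cocompact. It is a finite union of bi-Lipschitz images of closed $3$-cells in $\Lambda\times\Lambda\times\R$. Hence $\dim\Sigma=3$ and $\dimH\Sigma\le3+2\varepsilon$. Since $M$ has no geodesic surface, Theorem \ref{thm:main} gives $\dimH\Sigma>3$.
\end{proof}

\end{document}
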